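\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\def\M{\overline{M}}
\def\DD{\mathbb{D}}
\def\FF{\mathbb{F}}
\def\ZZ{\mathbb{Z}}
\def\B{\mathcal{B}}
\def\C{\mathcal{C}}
\def\cL{\mathcal{L}}
\def\cS{\mathcal{S}}
\def\NE{\overline{\mathrm{NE}}}
\def\one{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{The ample cone of $\M_g$ is intractable in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
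The F-conjecture, recently disproved by Alexeev, predicted that $O(g^3)$ linear inequalities describe the ample cone of $\M_g$. We show that in odd positive characteristic the conjecture has no efficient substitute. The clique problem reduces to ampleness on $\M_g$, so that under the exponential time hypothesis ampleness cannot be tested in polynomial time. Unconditionally, no polynomial number of linear inequalities decides nefness, even for divisors with polynomially bounded coefficients.
\end{abstract}
\maketitle

\section{Introduction}

This paper asks whether the ample cone of $\M_g$ has any usable description. The F-conjecture of Faber and Fulton proposed one: a divisor $a\lambda-\sum b_i\delta_i$ should be nef as soon as it is non-negative on the one-dimensional boundary strata, the F-curves. This is a list of $O(g^3)$ inequalities. Gibney, Keel and Morrison \cite{GKM} reduced the conjecture to $S_g$-invariant divisors on $\M_{0,g}$, and Fedorchuk \cite{Fed1} used cyclic covers to realize many of the predicted extremal rays there. The conjecture holds on $\M_{0,n}$ for $n\le 8$ \cite{KM,FM}, and on $\M_g$ for $g\leq 80$ in characteristic other than $2$ (see \cite[\S1.1]{Ale1}). Pixton \cite{Pix} refuted a stronger form of it, and Alexeev has now disproved the conjecture itself, both in characteristic $0$ \cite{Ale1} and, by small explicit examples, in positive characteristic \cite{Ale2}.

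A counterexample leaves room for a corrected conjecture. For instance, adding finitely many types of curves to the F-curves would still give polynomially many inequalities. We prove that in positive characteristic no such correction exists.

\begin{thmA}
Suppose the characteristic is $p>2$. For every $K\geq 2$ there is an algorithm that turns a graph on $n$ vertices into a genus $g=O_K(n^2)$ and a divisor on $\M_g$ with integer coefficients of size $O_K(g^{12})$, such that the divisor is ample if the graph has no $K$-clique, and is not nef if it has one. The running time is $O_K(n^c)$, where $c$ does not depend on $K$.

Consequently, if the exponential time hypothesis holds, then neither ampleness nor nefness on $\M_g$ can be decided in polynomial time, even when the coefficients are written in unary.
\end{thmA}

The exponential time hypothesis states that for some $\epsilon>0$, satisfiability of $3$-CNF formulae in $v$ variables cannot be decided in time $O(2^{\epsilon v})$. The next result needs no such hypothesis.

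\begin{thmB}
Suppose the characteristic is $p>2$. For every $d$ there are infinitely many $g$ with the following property. Among the divisors on $\M_g$ with integer coefficients of absolute value at most $g^{13}$, the nef ones are not the solutions of any system of at most $g^d$ linear inequalities.
\end{thmB}

Both theorems also hold for $\M_{0,g}/S_g$, and there $p=2$ is allowed. They rest on a new construction of divisors from bipartite matchings, which also shows that the F-conjecture is not true up to a constant factor. Recall that $\M_{0,n}$ is a blow-up of $\mathbb{P}^{n-3}$ whose hyperplane class is the cotangent class $\psi_\infty$ of a chosen marking \cite{Kap}.

\begin{thmC}
Suppose the characteristic is $p>0$. For all positive integers $k$ and $t$ there is a divisor $D=H\psi_\infty-\sum m_I\Delta_I$ on some $\M_{0,n}$, with $H>0$ and $m_I\geq 0$, that is nef on every boundary stratum of dimension at most $k$, but such that $D+tH\psi_\infty$ is not nef.
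\end{thmC}

We have not been able to prove Theorems A and B in characteristic $0$. The characteristic enters only through Section \ref{S:curves}, so they hold over any field of characteristic $0$ for which Corollary \ref{C:thick} is true.

Our curves are versions, for characters of large order, of Alexeev's paired power curves \cite{Ale2}; his divisors are also defined by an optimization over blocks of colliding points. We certify positivity by Fedorchuk's effective boundary criterion \cite{Fed2}. The idea of recording a subset of the markings by residues modulo distinct primes, and of adding a large nef divisor to control the unwanted strata, is due to Fedorchuk and Mellit \cite{FM}. They apply it to F-curves, while we need it for all curves.

\subsection{How a curve encodes a graph}
A symmetric divisor on $\M_{0,g}$ is given by a function $b$ with $b(x)=b(g-x)$. Take a curve $C\subset\M_{0,r}$ and attach fixed tails with $x_1,\dots,x_r$ points, where $\sum x_i=g$. If the divisor is nef, then
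\[
\sum_i(\psi_i\cdot C)\,b(x_i)\ \geq\ \sum_I(\Delta_I\cdot C)\,b\Bigl(\sum_{i\in I}x_i\Bigr).
\]
For $r=4$ these are the F-inequalities, and a violation is easy to find. Suppose instead that $C$ meets $\Delta_{\{i,j\}}$ for all pairs among $K$ of its markings. A violation may then require weights for which all the sums $x_i+x_j$ lie in a prescribed set, and finding them is a clique problem.

This is of no use unless $C$ is extremal. In Sections \ref{S:divisors} and \ref{S:curves} we show that there are arbitrarily complicated extremal rays. In Section \ref{S:grids} we find a suitable pattern of boundary divisors in them. In Section \ref{S:graphs} we construct symmetric divisors that can be negative only because of such a pattern.

\subsection{Notation and conventions}
We work over an algebraically closed field. A \emph{split} is a partition of the markings into two non-empty sides, and is named by either side $I$. It is \emph{proper} if both sides have at least two elements; then $\Delta_I$ is the boundary divisor. We set $\Delta_{\{i\}}=-\psi_i$, and for a function $f$ on splits we put
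\[
\DD(f)=-\sum_I f(I)\Delta_I .
\]
Every divisor class has this form. We abbreviate $\M_{0,V\cup\{\infty\}}$ to $\M_V$, and name its splits by the non-empty subsets of $V$. We use the following standard facts; see \cite{AC,Kap,KM,Fed2}.

\begin{enumerate}
\item[(P1)] On $\M_V$ we have $\DD(w)=0$ if $w$ is \emph{quadratic}, meaning that $w(I)=\sum_{a\in I}w_a+\sum_{\{a,b\}\subset I}w_{ab}$.
\item[(P2)] A partition of the markings into $r\ge4$ parts gives an \emph{attaching map} from $\M_{0,r}$, which glues on fixed tails. The pullback of $\DD(f)$ is obtained by restricting $f$ to unions of parts. For $\M_V$ we write the parts as $P_0\cup\{\infty\}$ and $P_i$, $i\in R$, and the source as $\M_R$.
\item[(P3)] Every curve is numerically a sum of images, under attaching maps, of curves that meet the interior of the source.
\item[(P4)] For a set $S$ of four markings let $X_S$ be the pullback of a point of $\M_{0,S}$. For each of the three proper splits of $S$, the class $X_S$ is the sum of the $\Delta_I$ inducing that split. On a curve meeting the interior, its degree is the degree of the cross-ratio of $S$.
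\item[(P5)] The class $\kappa=\DD(1)$ is ample, and $\kappa=\pi_j^*\kappa+\psi_j$, where $\pi_j$ forgets $j$. If the marking $j$ is placed at infinity, then $\psi_j$ is generated by the differences of the other markings. Also, $\psi_j$ is the sum of the boundary divisors separating $j$ from two given markings.
\end{enumerate}

A curve class $\gamma$ is a \emph{design} if $\Delta_I\cdot\gamma\geq0$ for all proper splits. Curves that meet the interior are designs. By (P5), a non-zero design has $\psi_j\cdot\gamma>0$ for all $j$.

\section{Divisors from matchings}\label{S:divisors}

For a family $\cS$ of subsets of $V$, we write $N(\cS)$ for its union.

\begin{lemma}\label{L:matching}
Let $\B$ be a family of subsets of $V$ with positive integer capacities $c(L)$, $L\in\B$, of sum at most $H$. Suppose that every member has more than $4H$ points, and that two members are either disjoint or share more than $4H$ points. Put
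\[
f(I)=\max_{\cS\subset\B}\Bigl(\sum_{L\in\cS}c(L)-|N(\cS)\setminus I|\Bigr).
\]
Then the pullback of $\DD(f)$ by any attaching map is an effective sum of boundary divisors.
\end{lemma}

\begin{proof}
Give each $L$ a supply of $c(L)$ tokens, and let $L_\tau$ be the owner of the token $\tau$. By the K\"onig--Ore formula \cite[\S1.3]{LP}, $f(I)$ is the number of tokens left unmatched by a maximum matching in which $\tau$ may be matched to any point of $L_\tau\setminus I$.

Suppose we choose pairwise disjoint two-point sets $e_\tau\subset L_\tau$, and let $w(I)$ be the number of $e_\tau$ contained in $I$. Then $w$ is quadratic. Also $w\geq f$, because the tokens with $e_\tau\not\subset I$ can be matched to distinct points outside $I$. Fix an attaching map and put $U=V\setminus P_0$. By (P1) and (P2), it suffices to choose the $e_\tau$ so that
\begin{equation}\label{E:tight}
w(U)\leq f(U),\qquad w(P_i)\leq f(P_i)\quad(i\in R).
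\end{equation}

Say that $L$ is \emph{housed} in $P_i$, $i\in R$, if $|L\setminus P_i|\leq2H$. If two housed members meet, they have the same house, since otherwise they would share at most $4H$ points. In particular a house is unique. Put $L^\circ=L\setminus P_i$ if $L$ is housed in $P_i$, and $L^\circ=L$ if it is not housed.

Take a maximum matching of tokens $\tau$ to points of $L_\tau\cap P_0$. Enlarge it along augmenting paths to a maximum matching of tokens $\tau$ to points of $L_\tau^\circ$. Matched points remain matched, so all but at most $f(U)$ tokens are matched into $P_0$.

Every unmatched token has a housed owner, since $|L|>H$. Let $u_i$ be the number of unmatched tokens with owner housed in $P_i$, and let $T_i$ be the set of tokens reachable from these by alternating paths. By maximality, every neighbour of $T_i$ is matched to a token of $T_i$. Hence $|L_\tau^\circ|\le H$ for $\tau\in T_i$, and so $L_\tau$ is housed. Successive owners along a path meet, so all of them are housed in $P_i$. Their union thus has exactly $|T_i|-u_i$ points outside $P_i$. This gives $f(P_i)\geq u_i$.

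Reserve the matched points and choose the $e_\tau$ one at a time; at most $2H$ points are used in all. If $\tau$ is unmatched, choose two unused points of $L_\tau$ in its house. If $\tau$ is matched to $x\in P_0$, pair $x$ with any unused point of $L_\tau$. If $\tau$ is matched to $x\in P_i$ with $i\in R$, then $L_\tau$ is not housed in $P_i$, and we pair $x$ with an unused point of $L_\tau\setminus P_i$. Now $w(U)\leq f(U)$ and $w(P_i)=u_i$, which proves \eqref{E:tight}.
\end{proof}

\begin{construction}\label{Con}
Fix integers $k\geq0$, $h\geq1$, $J\geq2$, and set
\[
s=hJ,\qquad H=2^{k+4}s.
\]
Let $\cL$ be a non-empty family of subsets of $V$, called \emph{blocks}, such that:
\begin{enumerate}
\item[(B1)] every block has more than $4H$ points, and two blocks are disjoint or share more than $4H$ points;
\item[(B2)] any $J$ blocks cover all but at most $s$ points of $V$.
\end{enumerate}
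For $\B\subset\cL$ and an integer $H'\leq H$, define
\[
f_{\B,H'}(I)=\max\Bigl\{H'-|V\setminus I|,\ \max_{\cS\subset\B,\ |\cS|<J}\bigl(h|\cS|-|N(\cS)\setminus I|\bigr)\Bigr\},
\]
and put $f=f_{\cL,H}$. The inner maximum lies in $[0,s)$.

For each $I$ fix a family $\cS(I)$ attaining $f(I)$, with $\cS(I)=\varnothing$ whenever $f(I)=H-|V\setminus I|$. We say that $I$ \emph{uses} the blocks of $\cS(I)$. Note that
\begin{equation}\label{E:uses}
\cS(I)\neq\varnothing\quad\Longrightarrow\quad|V\setminus I|>H-s .
\end{equation}
\end{construction}

\begin{lemma}\label{L:local}
If $h|\B|+s\leq H'\le H$, then the pullback of $\DD(f_{\B,H'})$ by any attaching map is an effective sum of boundary divisors.
\end{lemma}

\begin{proof}
Apply Lemma \ref{L:matching} to $\B\cup\{V\}$, with capacity $h$ for each block and $H'-h|\B|$ for $V$. The subfamilies containing $V$ contribute the term $H'-|V\setminus I|$. By (B2), a subfamily of $\B$ with at least $J$ members contributes at most $h|\B|+s-|V\setminus I|$, which is no larger.
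\end{proof}

\begin{lemma}\label{L:cover}
If the sets $I_1,\dots,I_m$ together use at least $J$ blocks, then their union misses at most $3s$ points of $V$.
\end{lemma}

\begin{proof}
Discarding some sets, we may assume that the family $\B$ of blocks they use has $J\le|\B|<2J$. For $\cS'\subset\cS(I)$, the optimality of $\cS(I)$ shows that at most $h|\cS(I)\setminus\cS'|$ points outside $I$ lie in $N(\cS(I))\setminus N(\cS')$. Apply this to $I_1,I_2,\dots$ in turn, taking for $\cS'$ the blocks of $\cS(I_j)$ already used by earlier sets. We find that at most $h|\B|<2s$ points of $N(\B)$ lie outside $\bigcup I_j$. Now use (B2).
\end{proof}

\begin{definition}
Let $\gamma$ be a design on $\M_R$. A set $Z\subset R$ is \emph{flat} if $X_S\cdot\gamma=0$ for all four-element $S\subset Z$. The design is \emph{$k$-thin} if there is a flat set $Z$ with $|R\setminus Z|\leq k$.
\end{definition}

\begin{theorem}\label{T:thin}
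In Construction \ref{Con}, the pullback of $\DD(f)$ by any attaching map is non-negative on every $k$-thin design $\gamma$.
\end{theorem}

\begin{proof}
Identify subsets of $R$ with unions of parts, and let $Z$ be flat with $|R\setminus Z|\le k$. By (P4), every $I$ with $\Delta_I\cdot\gamma\neq0$ is of one of two kinds:
\[
I=W\cup Q\qquad\text{or}\qquad I=(W\cup Z)\setminus Q.
\]
Here $W$ is one of at most $2^k$ unions of parts outside $Z$, and $Q$ is a part in $Z$ or is empty. Single parts are of the first kind, and $U=V\setminus P_0$ is of the second.

For fixed $W$, the sets of the first kind use fewer than $3J$ blocks. Otherwise we can divide them into two collections, each using at least $J$ blocks. By Lemma \ref{L:cover}, the union of each collection misses at most $3s$ points. These two unions intersect in $W$, so $|V\setminus W|\le6s\leq H-s$. This contradicts \eqref{E:uses}.

Call a part \emph{big} if it has more than $H-4s$ points.

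\smallskip
{\em Case 1: $|P_0|>3s$, or $Z$ has at most three big parts.}
Fix $W$. If $W\cup Z$ misses more than $3s$ points, then the sets of the second kind use fewer than $J$ blocks, by Lemma \ref{L:cover}. If not, then $|P_0|\leq 3s$, and by \eqref{E:uses} the set $(W\cup Z)\setminus Q$ uses a block only when $Q$ is big. So these sets use fewer than $3J$ blocks.

Let $\B$ be the family of blocks used by sets of either kind. Then $h|\B|\leq6\cdot2^ks$, and $f=f_{\B,H}$ on all these sets. We conclude by Lemma \ref{L:local}.

\smallskip
{\em Case 2: $|P_0|\leq3s$ and $Z$ has four big parts $Q_1,\dots,Q_4$.}
Let $\B$ be the family of blocks used by sets of the first kind. Put $H'=H-8s$ and
\[
f^\sharp(I)=f_{\B,H'}(I)+4s\cdot\one[Q_1\cup Q_2\subset I]+4s\cdot\one[Q_3\cup Q_4\subset I].
\]
The last two terms are quadratic on subsets of $R$, and $h|\B|+s\leq H'$. So $\DD(f^\sharp)\cdot\gamma\geq0$ by Lemma \ref{L:local}.

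A set of the first kind misses three of the $Q_i$, hence more than $H$ points, and $f^\sharp=f$ on it. Next, $f^\sharp(U)=H-|P_0|=f(U)$. If a set $I$ of the second kind contains all the $Q_i$, then $f^\sharp(I)\geq\max\{8s,H-|V\setminus I|\}\geq f(I)$. If it misses one of them, then $f(I)\leq4s\leq f^\sharp(I)$. Therefore
\[
\bigl(\DD(f)-\DD(f^\sharp)\bigr)\cdot\gamma=\sum_{I\ \mathrm{proper}}\bigl(f^\sharp(I)-f(I)\bigr)\,\Delta_I\cdot\gamma\geq0.\qedhere
\]
\end{proof}

\section{Power residue curves}\label{S:curves}

In this section the characteristic is $p>0$.

\begin{prop}\label{P:curve}
For all $k,t\geq0$ there are data as in Construction \ref{Con} such that $\DD(f)=H\psi_\infty-\sum_{I\ \mathrm{proper}}f(I)\Delta_I$, and $\DD(f)+tH\psi_\infty$ is not nef.
\end{prop}

\begin{proof}
For an integer $e\geq2$ prime to $p$, put $\epsilon=2^{-k-7}e^{-2}$ and $J=\lceil e\log(2/\epsilon)\rceil$. Since $J=O_k(e\log e)$, we can fix $e$ so that
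\begin{equation}\label{E:gap}
(1+t)\,2^{k+4}J\leq e^2 .
\end{equation}
Let $q\equiv1\pmod e$ be a large power of $p$. Put $d=(q-1)/e$ and $h=\lfloor\epsilon q/J\rfloor$. Then $s=\epsilon q+O(1)$ and $4H\leq q/(2e^2)$. Take $V=\FF_q$, with the $qe$ blocks
\[
L_{z,\zeta}=\{a\in\FF_q:(z-a)^d=\zeta\},\qquad z\in\FF_q,\quad\zeta^e=1 .
\]
Blocks with the same $z$ are disjoint. By Weil's bound for multiplicative character sums \cite[Theorem 5.41]{LN}, any $j$ blocks with distinct values of $z$ have $q/e^j+O(j\sqrt q)$ common points. For large $q$ this shows that the blocks are distinct and satisfy (B1). Given $J$ blocks, of which $n_z$ have first index $z$, the number of uncovered points is
\[
q\prod_z(1-n_z/e)+O_{e,J}(\sqrt q)\ \leq\ q\exp(-J/e)+O_{e,J}(\sqrt q).
\]
This is at most $s$ for large $q$, so (B2) holds. We have $f\geq0$, $f(\{a\})=0$, $f(V)=H$, and $f(L)\geq h$ for every block $L$.

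Let $C\colon\mathbb{P}^1\to\M_V$ be the curve that sends a general $z$ to the line marked by $\infty$ and the points $(z-a)^d$, $a\in V$. It meets the interior, and $\psi_\infty\cdot C\leq d$ by (P5). At $z\in\FF_q$ the markings that take the value $\zeta$ are exactly those in $L_{z,\zeta}$. Hence $\Delta_L\cdot C\geq1$ for every block $L$. By \eqref{E:gap},
\[
\bigl(\DD(f)+tH\psi_\infty\bigr)\cdot C\leq(1+t)Hd-qeh\leq h(e^2d-qe)<0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem C]
Every design on $\M_R$ with $|R|\leq k+3$ is $k$-thin. So Theorem \ref{T:thin} and (P3) show that the divisor $\DD(f)$ of Proposition \ref{P:curve} is nef on all strata of dimension at most $k$.
\end{proof}

A ray of the closed cone of curves $\NE$ is \emph{exposed} if it is the zero set in $\NE$ of a nef real divisor.

\begin{corollary}\label{C:thick}
For every $k$, some $\NE(\M_R)$ has an exposed ray spanned by a design that is not $k$-thin.
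\end{corollary}

\begin{proof}
Suppose not, and take $f$ from Proposition \ref{P:curve} with $t=0$. We show by induction on $|R|$ that the pullback $E$ of $\DD(f)$ by any attaching map $\M_R\to\M_V$ is nef. For $R=V$ this is a contradiction.

By Straszewicz's theorem \cite[Theorem 18.6]{Roc}, it suffices to show that $E\cdot\gamma\geq0$ when $\gamma$ spans an exposed ray. If $\gamma$ is a design, use Theorem \ref{T:thin}. Otherwise $\Delta_I\cdot\gamma<0$ for some proper split. Now $\NE(\M_R)$ is the sum of the image of $\NE(\Delta_I)$ and the subcone on which $\Delta_I\geq0$. So the extremal class $\gamma$ comes from $\NE(\Delta_I)$. The restriction of $E$ to $\Delta_I$ is nef, by the inductive hypothesis applied to the two factors of $\Delta_I$.
\end{proof}

\section{Grids in extremal rays}\label{S:grids}

Let $\Sigma=\{a_1,\dots,a_m\}$. A \emph{standard family} on $\Sigma$ is a sequence $T_1,\dots,T_m$ given by one of the four rules
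\[
T_i=\{a_i\},\qquad T_i=\Sigma\setminus\{a_i\},\qquad T_i=\{a_1,\dots,a_i\},\qquad T_i=\{a_i,\dots,a_m\}.
\]
Its incidence matrix has determinant $\pm1$ or $\pm(m-1)$.

\begin{definition}
A \emph{grid of order $m$} in a design $\gamma$ on $\M_R$ consists of disjoint $m$-element sets $\Sigma,\Sigma'\subset R$, standard families $(T_i)$ and $(T'_j)$ on them, and proper splits $I_{ij}\subset R$ such that
\[
\Delta_{I_{ij}}\cdot\gamma>0,\qquad I_{ij}\cap\Sigma=T_i,\qquad I_{ij}\cap\Sigma'=T'_j .
\]
\end{definition}

\begin{prop}\label{P:grid}
For every $m\geq3$ there is a $k$ such that every design that is not $k$-thin has a grid of order $m$.
\end{prop}

\begin{proof}
We use Ramsey's theorem and its product version \cite{GRS}. Call a proper split $I$ \emph{active} if $\Delta_I\cdot\gamma>0$. By (P4), each of the three proper splits of a non-flat quadruple is induced by an active split, while no proper split of a flat quadruple is.

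If the quadruples $abcd$ and $abce$ are flat, then so is their union. Indeed, suppose that $abde$, say, is not flat. An active split separates $ad$ from $be$. Depending on the side containing $c$, it separates $ac$ from $be$ or $ad$ from $bc$, a contradiction. By repeated use of this observation, a point that forms a flat quadruple with three points of a flat set $Z$ can be added to $Z$.

\smallskip
{\em Step 1. Given $m_1\ge3$, if $k$ is large there are disjoint $m_1$-element sets $Y,Y'\subset R$ such that no quadruple with two points in each is flat.}

Let $Z$ be a flat set of the largest size, and let $m_2$ be large compared with $m_1$. We have $|R\setminus Z|>k$. If $|Z|<m_2$, then for large $k$ Ramsey's theorem gives $2m_1$ points containing no flat quadruple, and we are done.

If $|Z|\geq m_2$, the product Ramsey theorem gives $Y\subset Z$ and $Y'\subset R\setminus Z$ of size $m_1$ for which the quadruples in question are all flat or all non-flat. In the first case take distinct $z_1,z_2,z_3\in Y$ and $a,a'\in Y'$. Since $z_1z_2aa'$ and $z_1z_3aa'$ are flat, so is $z_1z_2z_3a$. Then $Z\cup\{a\}$ is flat, which is impossible.

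\smallskip
{\em Step 2.} Order $Y$ and $Y'$ linearly, and put $\ell=6m+2$. In an $\ell$-element subset, mark the elements in positions $2m+1$ and $4m+2$. For each pair of $\ell$-element subsets of $Y$ and $Y'$, choose an active split that separates the two marked elements in each subset. Record its intersections with the two subsets as binary words. If $m_1$ is large, we can shrink $Y$ and $Y'$ to sets of size $(m+1)(\ell+1)$ on which the pair of words $(u,u')$ is always the same.

The marked letters of $u$ are different, and they cut $u$ into three gaps of length $2m$. Each gap has $m$ equal letters. Whether or not these letters agree in all three gaps, $u$ contains one of
\[
0^m10^m,\qquad 1^m01^m,\qquad 1^m0^m,\qquad 0^m1^m
\]
as a subsequence. Hence it contains as subsequences the indicator words of all members of a standard family $(T_i)$. The same holds for $u'$ and a family $(T'_j)$.

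Choose $\Sigma\subset Y$ of size $m$, with at least $\ell$ elements of $Y$ before, between and after its elements, and choose $\Sigma'\subset Y'$ likewise. Given $i$ and $j$, extend $\Sigma$ and $\Sigma'$ to $\ell$-element subsets in which they occupy the positions of the subsequences representing $T_i$ and $T'_j$. Let $I_{ij}$ be the split chosen for these subsets.
\end{proof}

From now on we fix $K\geq2$. Corollary \ref{C:thick} and Proposition \ref{P:grid} give an exposed ray of some $\NE(\M_V)$ spanned by a design $\gamma$ with a grid of order $K+1$. We index the grid by $0\leq i,j\leq K$, and put
\[
\C=\{I_{ij}\}\ \cup\ \bigl\{\{a\}:a\in V\setminus(\Sigma\cup\Sigma')\bigr\}.
\]
Set $\sigma_I=-1$ for $I=I_{ij}$ and $\sigma_I=1$ for the singletons in $\C$. If $\one_I$ is the function equal to $1$ at $I$ and to $0$ elsewhere, then $\DD(\sigma_I\one_I)\cdot\gamma>0$ for all $I\in\C$.

\begin{lemma}\label{L:threshold}
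There are an integer-valued function $\varphi$ on the splits of $\M_V$ and an integer $\mu>0$ such that $\DD(\varphi)$ is not nef, while
\[
\DD\Bigl(\varphi+\mu\sum_{I\in\C}\theta_I\sigma_I\one_I\Bigr)
\]
is ample for every non-zero $\theta\in\{0,1,2\}^{\C}$.
\end{lemma}

\begin{proof}
Let $D_0$ be a nef real divisor exposing $\gamma$, and let $E_\theta=\DD(\sum\theta_I\sigma_I\one_I)$. Then $E_\theta\cdot\gamma>0$. On the compact set of classes in $\NE$ with $\kappa=1$ and $E_\theta\leq0$, the divisor $D_0$ is therefore bounded below by a positive number. By Kleiman's criterion, there is a rational $\epsilon>0$ for which all the divisors $D_0+\epsilon E_\theta$ are ample. Ampleness is an open condition, and $D_0$ lies on the boundary of the nef cone. Replace $D_0$ by a nearby rational divisor that is not nef, and clear denominators.
\end{proof}

\section{From graphs to divisors}\label{S:graphs}

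The data $V,\C,\varphi,\mu$ depend only on $K$ and on the field, and are built into the algorithm. Fix distinct primes $p_a$, $a\in V$, with product $P$. Let $G$ be a graph on $\{1,\dots,n\}$. Let $N$ be the least integer greater than $8n^2$ with $N\equiv1\pmod{PK}$, and put
\[
g=(|V|+1)PN .
\]

\subsection{Cliques as labellings}
To each $I\in\C$ we assign a set $R_I(G)\subset\ZZ/N$, stable under negation. It is $\{0\}$ for the singletons and for $I_{00}$. For $i,j\geq1$, with $u,v$ ranging over the vertices and with independent signs, put
\begin{gather*}
R_{I_{i0}}(G)=\{\pm u\},\qquad R_{I_{0j}}(G)=\{\pm3nv\},\qquad R_{I_{ii}}(G)=\{\pm u\pm3nu\},\\
R_{I_{ij}}(G)=\{\pm u\pm3nv:\ uv\text{ is an edge of }G\}\quad(i\neq j).
\end{gather*}
The residue of $\pm u\pm3nv$ modulo $N$ determines $u$ and $v$. In particular $R_I(G)\cap R_I(G')=R_I(G\cap G')$. For $y\colon V\to\ZZ/N$, write $y(I)=\sum_{a\in I}y(a)$.

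\begin{lemma}\label{L:label}
The graph $G$ has a $K$-clique if and only if some $y\colon V\to\ZZ/N$ satisfies $y(I)\in R_I(G)$ for all $I\in\C$.
\end{lemma}

\begin{proof}
Such a $y$ vanishes outside $\Sigma\cup\Sigma'$, so $y(I_{ij})=y(T_i)+y(T'_j)$. Hence
\[
y(I_{ij})=y(I_{i0})+y(I_{0j})-y(I_{00})=\pm u_i\pm3nv_j
\]
for certain vertices $u_i,v_j$ and all $i,j\ge1$. The diagonal conditions give $u_i=v_i$, and the others say that $u_1,\dots,u_K$ form a clique.

Conversely, given a clique, solve $y(T_0)=y(T'_0)=0$, $y(T_i)=u_i$ and $y(T'_j)=3nu_j$, with $y=0$ outside $\Sigma\cup\Sigma'$. This is possible because $N$ is prime to $K$.
\end{proof}

\subsection{The symmetric divisor}
For the sake of Theorem B we work with two graphs $G,G'$ on $\{1,\dots,n\}$. For $x\in\ZZ$, put $\supp x=\{a\in V:p_a\nmid x\}$. If $\supp x=I\in\C$, let $\theta(x)\in\{0,1,2\}$ be the number of the sets $R_I(G),R_I(G')$ that do not contain $x$, and put
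\[
\beta(x)=\varphi(I)+\mu\sigma_I\theta(x).
\]
Otherwise put $\beta(x)=\varphi(\supp x)$, where $\varphi(\varnothing)=0$. Then $|\beta|\leq B:=\max|\varphi|+2\mu$. Define
\[
u(x)=\one[\supp x=\varnothing],\qquad \ell_{ab}(x)=\one[\supp x\cap\{a,b\}\neq\varnothing].
\]
With $M=24(B+1)g^5$, our function is
\[
b=\beta+Mu+M^2\sum_{\{a,b\}\subset V}\ell_{ab},
\]
the sum being over two-element subsets. The last term is modelled on the Hodge class of a cyclic cover: for a prime degree $p_a$, that class is a multiple of the divisor given by $\one[p_a\nmid x]$ \cite[Proposition 3.1]{Fed1}.

All these functions are even and have period $PN$. Thus $I\mapsto b(|I|)$ is a function on the splits of $\M_{0,g}$, and defines a symmetric divisor $\DD(b)$.

\begin{prop}\label{P:yes}
If $G\cap G'$ has a $K$-clique, then $\DD(b)$ pulls back to $\DD(\varphi)$ under an attaching map $\M_V\to\M_{0,g}$.
\end{prop}

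\begin{proof}
Take $y$ from Lemma \ref{L:label}. For $a\in V$, choose $1\leq x_a\leq PN$ congruent to $1$ modulo $p_a$, to $0$ modulo $P/p_a$, and to $y(a)$ modulo $N$. Use parts of sizes $x_a$, and a part of size $g-\sum x_a$ for $\infty$. For $\varnothing\ne I\subset V$, the sum $x(I)$ has support $I$. So $\beta(x(I))=\varphi(I)$ and $u(x(I))=0$. Finally, $I\mapsto\ell_{ab}(x(I))$ is quadratic.
\end{proof}

\begin{prop}\label{P:no}
If $G\cap G'$ has no $K$-clique, then $\DD(b)$ is nef.
\end{prop}

\begin{proof}
By (P3), we consider an attaching map with parts of sizes $x_1,\dots,x_r$, and a curve $C\subset\M_{0,r}$ meeting the interior. We regard $b,\beta,u,\ell_{ab}$ as functions on the splits of $\M_{0,r}$, by evaluating them at $x(I)=\sum_{j\in I}x_j$.

Put $Z_a=\{j:p_a\nmid x_j\}$ and $Z=\bigcup_aZ_a$. No $Z_a$ is a singleton, since $p_a\mid g$. We say that the weights form a \emph{star} if there is a marking $o$ such that every non-empty $Z_a$ consists of $o$ and one other marking.

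Let $\xi$ be the maximum of $X_S\cdot C$ over all quadruples $S$, and let $\zeta$ be the maximum over $S\subset Z$, with $\zeta=0$ if $|Z|\leq3$. By (P4) and (P5) we have $\sum_I|\Delta_I\cdot C|\leq g^5\xi$, and so
\begin{equation}\label{E:beta}
\DD(\beta)\cdot C\geq-Bg^5\xi .
\end{equation}

{\em Step 1: the auxiliary terms.} For a set $Y$ of markings, let $\chi_Y(I)$ be $1$ if both sides of the split meet $Y$, and $0$ otherwise. Then $\DD(\chi_Y)$ is the pullback of $\kappa$ from $\M_{0,Y}$, and is zero if $|Y|\leq3$. By (P5), $\DD(\chi_Y)-\DD(\chi_{Y'})$ is nef for $Y'\subset Y$.

For $Y=Z_a\cup Z_b$ we have $\ell_{ab}\leq\chi_Y$, with equality on singletons. So $\DD(\ell_{ab})\cdot C\geq\DD(\chi_Y)\cdot C\geq0$. Therefore $\Lambda:=\sum\DD(\ell_{ab})\cdot C$ is non-negative, and
\begin{equation}\label{E:Lambda}
X_S\cdot C\leq\Lambda\qquad\text{whenever }S\subset Z_a\cup Z_b .
\end{equation}

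Next, $\DD(u)=\kappa-\DD(\chi_Z)-\sum\Delta_I$, where the sum is over the splits with $\supp x(I)=\varnothing$ and both sides meeting $Z$. Such a split has at least two points of $Z$ on each side, so the sum has degree at most $g^5\zeta$ on $C$. For a star there are no such splits.

If $j\notin Z$, then $\kappa-\DD(\chi_Z)-\psi_j$ is nef by (P5). Moreover $\xi\leq2\psi_j\cdot C$, since every cross-ratio is a ratio of sections of $2\psi_j$. Put $\eta=0$ if $Z$ contains all the markings, and $\eta=\xi/2$ otherwise. We obtain
\begin{equation}\label{E:u}
\DD(u)\cdot C\geq\eta-g^5\zeta,\qquad\text{and}\qquad\DD(u)\cdot C\geq\eta\ \text{ for a star}.
\end{equation}

{\em Step 2: if the weights do not form a star, then $\zeta\leq12\Lambda$.}
We may assume $|Z|\geq4$. View the markings as rational functions on the normalization of $C$. A cross-ratio has degree one in each argument. So it suffices to place three markings at $0,1,\infty$ in such a way that all other points of $Z$ have degree at most $3\Lambda$.

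If some $Z_a$ has at least three points, use three of them and apply \eqref{E:Lambda}. Otherwise the non-empty $Z_a$ are pairs, they cover at least four points, and they have no common point. Two of them are then disjoint. Place these at $\{0,\infty\}$ and $\{1,v\}$, so that $\deg v\leq\Lambda$.

Suppose another pair consists of one of these four points and a new point $y$. Together with the pair that it does not meet, it has a cross-ratio $\nu$ of degree at most $\Lambda$. Since $y$ has degree at most one in each of $\nu$ and $v$, we get $\deg y\leq2\Lambda$.

Suppose a pair $\{y,z\}$ is disjoint from both. By \eqref{E:Lambda}, we have $z=\rho y$ and
\[
(y-1)(\rho y-v)=\nu\,(y-v)(\rho y-1),
\]
where $\rho$ and $\nu$ have degree at most $\Lambda$. This is a quadratic equation for $y$ with leading coefficient $\rho(1-\nu)\neq0$. Its coefficients have degree at most one in each of $\rho,\nu,v$, so they define a map to $\mathbb{P}^2$ of degree at most $3\Lambda$. By Gauss's lemma, that degree is the sum of the degrees of the two roots. Hence $\deg y\leq3\Lambda$, and the same holds for $z$.

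\smallskip
{\em Step 3: conclusion.} If the weights do not form a star, then $M^2\Lambda\geq2Mg^5\zeta$. By \eqref{E:beta} and \eqref{E:u},
\[
\DD(b)\cdot C\geq-Bg^5\xi+M\eta+Mg^5\zeta.
\]
This is non-negative, because either $\eta=\xi/2$ or $\zeta=\xi$. If the weights form a star and $Z$ omits a marking, then $\DD(b)\cdot C\geq-Bg^5\xi+M\xi/2\geq0$.

There remains a star with centre $o$ in which $Z$ contains every marking. It suffices to show that $\DD(\beta)$ is nef. The sets $P_j=\supp x_j$, $j\neq o$, are non-empty and disjoint. They define an attaching map $\M_{0,r}\to\M_V$, with $o$ corresponding to the part containing $\infty$. For a set $A$ of markings with $o\notin A$, we have $\supp x(A)=P_A:=\bigcup_{j\in A}P_j$.

For $I\in\C$, put $\theta_I=\theta(x(A))$ if $I=P_A$, and $\theta_I=1$ if $I$ is not of this form. By (P2), $\DD(\beta)$ is the pullback of $\DD(\varphi+\mu\sum\theta_I\sigma_I\one_I)$. By Lemma \ref{L:threshold}, it is nef unless all $\theta_I$ vanish. If they all vanish, define $y$ to be $x_j\bmod N$ at one chosen element of each $P_j$, and $0$ elsewhere. Then $y(I)\in R_I(G)\cap R_I(G')$ for all $I\in\C$. By Lemma \ref{L:label}, $G\cap G'$ has a $K$-clique, contrary to our assumption.
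\end{proof}

\subsection{Proofs of Theorems A and B}
Attaching $g$ copies of a fixed one-pointed nodal curve of genus one defines a map $\M_{0,g}\to\M_g$. Write $b_i=b_{g-i}$ for $0<i<g$. The pullback of $a\lambda-\sum_{i=0}^{\lfloor g/2\rfloor}b_i\delta_i$ is the symmetric divisor given by the function $i\mapsto b_i$. By \cite[Theorems 0.3 and 2.1]{GKM}, in characteristic other than $2$ the divisor is nef provided that this pullback is nef and
\begin{equation}\label{E:GKM}
a-12b_0+b_1\geq0,\qquad2b_0\geq b_i\geq0,\qquad b_i+b_j\geq b_{i+j}\qquad(i,j\geq1,\ i+j<g).
\end{equation}

Put $B'=B+M+M^2|V|^2$, so that $|b|\leq B'$, and take
\[
b_i=b(i)+2B'\,i(g-i)\quad(0<i<g),\qquad b_0=2B'g^2,\qquad a=12b_0 .
\]
Then \eqref{E:GKM} holds. The pullback is $\DD(b)$, because $i(g-i)$ is quadratic. Since $\DD(\varphi)$ is not nef, we can fix an integer $\omega>0$, depending only on $K$ and the field, such that $\omega\,\DD(\varphi)+\kappa$ is not nef on $\M_V$. Define
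\[
D(G,G')=\omega\Bigl(a\lambda-\sum b_i\delta_i\Bigr)+(12\lambda-\delta).
\]
The class $12\lambda-\delta$ is ample in every characteristic \cite{Cor}, and it pulls back to $\kappa$. By Propositions \ref{P:yes} and \ref{P:no}, the divisor $D(G,G')$ is ample if $G\cap G'$ has no $K$-clique, and is not nef if it has one. Its coefficients are integers of size $O_K(g^{12})$. By construction,
\begin{equation}\label{E:mid}
D(G,G)+D(G',G')=2D(G,G').
\end{equation}
On $\M_{0,g}/S_g$ we use $\omega\,\DD(b)+\kappa$ instead. This has the same properties, also when $p=2$.

\begin{proof}[Proof of Theorem A]
The algorithm outputs $D(G,G)$. It has $O_K(n^2)$ coefficients, and each is computed from $G$ by a bounded number of arithmetic operations and table look-ups.

Suppose that ampleness or nefness can be decided in polynomial time. Then for every $K$, the existence of a $K$-clique can be decided in time $O_K(n^{c'})$, with $c'$ independent of $K$. Given a $3$-CNF formula with $m$ clauses, divide the clauses into $K$ groups of nearly equal size. Form a graph whose vertices are the satisfying assignments of the individual groups, and join compatible assignments of different groups. It has at most $K\cdot7^{\lceil m/K\rceil}$ vertices, and it has a $K$-clique exactly when the formula is satisfiable. Thus satisfiability is decidable in time $O(2^{\epsilon m})$ for every $\epsilon>0$. By the sparsification lemma \cite{IPZ}, this contradicts the exponential time hypothesis.
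\end{proof}

\begin{proof}[Proof of Theorem B]
Take $K>2d$ and $n$ large, so that the coefficients of all $D(G,G')$ are at most $g^{13}$. For each $K$-element set $Q$ of vertices, let $G_Q$ be the graph whose edges are the pairs in $Q$. The divisor $D(G_Q,G_Q)$ is not nef, so it violates some inequality of any system describing nefness in this range.

Two different sets $Q,Q'$ cannot lead to the same inequality. Otherwise, by \eqref{E:mid}, that inequality would be violated by $D(G_Q,G_{Q'})$, which is ample. So the system has at least $\binom nK$ members. Since $8n^2<g=O_K(n^2)$, this number exceeds $g^d$ for all large $n$.
\end{proof}

\end{document}
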